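\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ul}{\underline}
\newcommand{\on}{\operatorname}
\newcommand{\Fuk}{\on{Fuk}}
\newcommand{\Floer}{\on{Floer}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\ind}{\on{ind}}
\newcommand{\pt}{\on{pt}}
\newcommand{\ev}{\on{ev}}
\newcommand{\id}{\on{id}}
\newcommand{\dgCat}{\on{dgCat}}

\begin{document}

\title{Chain-level functoriality for Lagrangian correspondences}
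\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the Wehrheim--Woodward $2$-category of closed monotone symplectic manifolds, and its categorification $2$-functor, to the chain level, over the integers or any field. The result is a differential graded $2$-category whose morphism categories are quasi-equivalent to the extended Fukaya categories of correspondences. Both compositions are strictly associative and satisfy a strict interchange law; only the identity $1$-morphisms are weak. In particular we obtain a symplectic $(\infty,2)$-category. Its composition agrees with geometric composition when the latter is embedded or, more generally, a connected covering.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A Lagrangian correspondence from $M_0$ to $M_1$ is a Lagrangian submanifold of $M_0^-\times M_1$. Symplectomorphisms and symplectic reductions both give examples, and Weinstein \cite{We} proposed to treat all correspondences as morphisms between symplectic manifolds. The difficulty is that the geometric composition
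$$
L_{01}\circ L_{12}=\pi_{02}(L_{01}\times_{M_1}L_{12})\subset M_0^-\times M_2
$$
need not be a submanifold. Wehrheim and Woodward \cite{WW} therefore used sequences of correspondences, composed by concatenation $\#$. In the monotone case they constructed a $2$-category $\Floer^\#$ whose $2$-morphisms are quilted Floer cohomology classes, and a categorification $2$-functor from $\Floer^\#$ to the $2$-category of categories. They showed that $L_{01}\#L_{12}$ is isomorphic to $L_{01}\circ L_{12}$ when the composition is embedded.

Cones, modules and most other constructions with Fukaya categories require cochains rather than cohomology, and parts of this theory have been lifted accordingly. Ma'u, Wehrheim and Woodward \cite{MWW} defined extended Fukaya categories $\Fuk^\#(M_0,M_1)$, and $A_\infty$ functors that respect embedded composition up to homotopy. Fukaya \cite{Fu} treated unobstructed immersed correspondences between arbitrary closed symplectic manifolds, over the real Novikov ring, and obtained composition bifunctors that are associative up to homotopy equivalence. Neither work provides the higher coherences of a chain-level $2$-category. The construction of such a $2$-category, with morphism categories $\Fuk^\#(M_0,M_1)$ and with a categorification functor, is posed as an open problem in \cite[Section 1.1]{MWW}. Bottman's symplectic $(A_\infty,2)$-category \cite{AB} is meant to solve a more general version of this problem by shrinking strips. Its algebraic foundations are laid in \cite{BW}, where the geometric construction is described as work in progress.

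In this paper we construct the chain-level $2$-category for closed monotone manifolds, with coefficients in $\Z$ or in any field. For each monotonicity constant $\tau>0$ we define a differential graded (dg) $2$-category $\F$. Its $1$-morphisms are nonempty sequences of monotone correspondences of minimal Maslov number at least three; the precise assumptions are in Section~\ref{s:diagrams}. Its $2$-morphisms form complexes homotopy equivalent to the quilted Floer complexes, and there are quasi-equivalences
$$
\F(M_0,M_1)\simeq\Fuk^\#(M_0,M_1).
$$
The structure is more rigid than the problem asks for. The vertical composition $\circ$ and the horizontal composition $\#$ are strictly associative chain maps, and the interchange law
\begin{equation}\label{interchange}
(x\#y)\circ(x'\#y')=(-1)^{|y||x'|}\,(x\circ x')\#(y\circ y')
\end{equation}
holds exactly. Only the identity $1$-morphisms, which are given by diagonals, are weak. With $\Z_2$ coefficients, passing to cohomology recovers $\Floer^\#$. These statements make up Theorem~\ref{main}. It follows that categorification is a strict dg $2$-functor
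$$
\Phi:\F\longrightarrow\dgCat,\qquad M\longmapsto\F(\pt,M)\simeq\Fuk^\#(M)
$$
(Theorem~\ref{categorification}), and that $\F$ determines an $(\infty,2)$-category (Corollary~\ref{infty}).

We also prove that there is a quasi-isomorphism of $1$-morphisms
$$
L_{01}\#L_{12}\cong(L_{01}\circ L_{12},\E_{02})
$$
whenever the fiber product is transverse and is a connected covering of an admissible correspondence (Theorem~\ref{composition}). Here $\E_{02}$ is a local system pushed forward from the fiber product. Embedded compositions are included, and the symplectic manifolds need not be spin.

The construction never shrinks a strip. It rests on the following observation. If all sequences are nonempty, then every patch of a quilt that composes $2$-morphisms is a disk, so the quilts of a given combinatorial type form a contractible space. The Floer complexes therefore carry a homotopy coherent action of the discrete operad of planar string diagrams, which we make strict by the method of Boardman and Vogt \cite{BV}. That composition can be made strict at the price of weak identities is an idea of Simpson, confirmed for braided monoidal categories by Joyal and Kock \cite{JK}. A chain-level operad action in Hamiltonian Floer theory was constructed in \cite{AGV}. For geometric composition we adapt the Y-shaped quilt and the energy argument of Lekili and Lipyanskiy \cite{LL}, adding signs and local systems.

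Our results fall short of the program of \cite{AB,BW}. We do not treat non-monotone or noncompact manifolds, disks of Maslov index two, or general immersed compositions, and our $1$-morphisms remain sequences. Moreover, we compare our functors with those of \cite{MWW} only on cohomology, and we construct our own signs without comparing them with those of \cite{WWo}.

\section{Diagrams of Lagrangian correspondences}\label{s:diagrams}

Fix $\tau>0$, and let $R$ be $\Z$ or a field. Complexes are $\Z_2$-graded complexes of free $R$-modules. Tensor products obey the Koszul sign rule, so they may be indexed by unordered finite sets. Morphisms in $2$-categories are composed from left to right, as in \cite{WW}. We fix a set of symplectic manifolds, including the point, that satisfy the following condition.
\begin{itemize}
\item[\bf(M):] $M$ is closed and connected, $[\omega]=\tau c_1(TM)$, and the minimal Chern number is at least two.
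\end{itemize}
For each $M$ we choose a unitary connection with Chern form $2\omega/\tau$ on the line bundle $\kappa_M=(\Lambda^{\rm top}_{\mathbb C}TM)^{\otimes2}$. If $L\subset M^-\times M'$ is Lagrangian, its tangent spaces trivialize $\kappa_M^{-1}\otimes\kappa_{M'}$ over $L$. In this trivialization the connection is a closed one-form $\alpha_L$. We call a closed Lagrangian submanifold $L$ \emph{admissible} if it satisfies the following conditions.
\begin{itemize}
\item[\bf(L1):] $\alpha_L$ is exact.
\item[\bf(L2):] $L$ is oriented and, unless $2=0$ in $R$, the bundle $TL\oplus TM|_L$ admits a spin structure.
\item[\bf(L3):] The minimal Maslov number of $L$ is at least three.
\end{itemize}

\begin{remark}\label{hyp}
Condition (L1) is the balancing condition of \cite{Se2}. The period of $\alpha_L$ on the boundary of a disk is proportional to the Maslov index minus $2/\tau$ times the area. Hence (L1) implies monotonicity. It follows from monotonicity if the image of $\pi_1(L)$ in $\pi_1(M\times M')$ is torsion, as is assumed in \cite{WW}. The bound on the Chern number in (M) is forced by (L3) as soon as $L$ is nonempty. Every diagonal $\Delta_M$ is admissible, since $\alpha_{\Delta_M}=0$ and $TM\oplus TM$ has a canonical spin structure.
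\end{remark}

\begin{definition}
A \emph{brane} from $M$ to $M'$ is an admissible $L\subset M^-\times M'$ with a spin structure as in (L2) and a $\Z_2$-graded local system $\E$ of finitely generated free $R$-modules. A \emph{sequence} $\ul L$ is a nonempty composable sequence of branes. A \emph{pair} $c=(\ul L,\ul L')$ consists of two sequences from the same $M$ to the same $M'$, called its source and target.
\end{definition}

\begin{definition}
A \emph{diagram} $\Gamma$ is a finite graph in the unit square with the following properties.
\begin{enumerate}
\item Each edge is the graph of a function of the height and is directed upwards. It starts at a node or on the bottom side, and ends at a node or on the top side.
\item The nodes lie in the interior, and each has at least one incoming and one outgoing edge. There is at least one edge.
\item The complementary regions are labeled by symplectic manifolds. Each edge is labeled by a brane from the manifold on its left to the manifold on its right.
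\end{enumerate}
Diagrams are identified if they differ by a homeomorphism of the square that preserves each side, the directions and the labels.
\end{definition}

These are progressive diagrams in the sense of \cite{JS}. The incoming and outgoing edges at a node $v$ form a pair $c_v$. The edges on the bottom and top sides form a pair $c_\infty$, the \emph{boundary} of $\Gamma$. We write $1_{\ul L}$ for the diagram without nodes and with edges $\ul L$. We write $\langle c\rangle$ for the diagram with one node at which all edges meet, with $c_v=c_\infty=c$.

Diagrams can be stacked, $\Gamma\circ\Gamma'$, or placed side by side, $\Gamma\#\Gamma'$. These operations are associative and satisfy the interchange law. The diagrams $1_{\ul L}$ are units for $\circ$, and $1_{\ul L}\#1_{\ul L'}=1_{\ul L\#\ul L'}$. A diagram with boundary $c_v$ can also be \emph{substituted} for the node $v$, and substitution is associative.

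The edges of a pair divide a circle into \emph{sectors}. These are the source sectors, between two edges of the source, the target sectors, between two edges of the target, and two lateral sectors. A \emph{corner} of a region is a sector, at a node or at the boundary, that lies in this region.

\begin{lemma}\label{disks}
An automorphism of a diagram fixes all nodes and edges. Every region is a disk. It has exactly one corner, called its \emph{root}, that is either a source sector at a node or a target or lateral sector at the boundary.
\end{lemma}

\begin{proof}
Every node is joined to the top side by a directed path. An automorphism fixes the edges on the top side and preserves the cyclic order at each node, so it fixes everything.

Now move a horizontal line upwards. When it passes a node, the intervals in the source sectors disappear and those in the target sectors appear. By (2), the two lateral intervals continue and remain distinct. Thus each region is swept out by a single interval. This interval ends either in a source sector of a node or on the top side.
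\end{proof}

\section{Quilted Floer complexes and their orientations}\label{s:floer}

Let $c$ be a pair with $k$ edges in all. The lines $t\in\Z$ divide the cylinder $\R\times\R/k\Z$, with coordinates $(s,t)$, into strips labeled by the sectors of $c$. A \emph{Floer datum} consists of a $t$-dependent Hamiltonian $H_t$ and a compatible almost complex structure $J_t$ on each strip. Its \emph{generators} are the tuples of Hamiltonian chords, one for each sector, whose endpoints are related by the correspondences. A datum is \emph{regular} if its generators are nondegenerate and its Floer trajectories are cut out transversely. Regular data are dense \cite{WWq,WWc}. Floer data are regular unless we say otherwise.

\begin{definition}
Let $\Gamma$ be a diagram with Floer data for its nodes and its boundary. A \emph{quilt of type $\Gamma$} consists of the following.
\begin{enumerate}
\item An oriented Riemannian surface $(S,g)$ with embedded lines, the \emph{seams}, modeled on the open square with the nodes removed and with the edges of $\Gamma$. The closed regions are the \emph{patches}. Each seam has a neighborhood isometric to $\R\times(-\epsilon,\epsilon)$.
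\item Isometric identifications of the ends of $S$ with the half-cylinders of the corresponding pairs. The end at a node is \emph{incoming}, $s\ll0$, and the end at the boundary is \emph{outgoing}, $s\gg0$.
\item On each patch $P$, with label $M_P$, a domain-dependent compatible almost complex structure $J$, and a one-form $K$ with values in $C^\infty(M_P)$ that vanishes on vectors tangent to the seams. Far out on each end, $(J,K)=(J_t,H_t\,dt)$.
\end{enumerate}
\end{definition}

The local reflection in a seam is an isometry. So the seams are real analytic, and $S$ is a quilted surface in the sense of \cite{WWp}. An isomorphism between two quilts is unique if it exists, since it is an isometry that is prescribed on an end. Gluing an outgoing end to an incoming end with the same Floer datum corresponds to substitution of diagrams.

We consider tuples $u$ of maps $P\to M_P$ that satisfy the Lagrangian seam conditions and converge to generators $x_v,x_\infty$ at the ends. Such a tuple is a \emph{solution} if $(du-X_K)^{0,1}=0$. Let $D_u$ be the linearized operator, and put $E(u)=\int u^*\omega-d(u^*K)$. For a solution, $E(u)$ differs from the geometric energy $\frac12\int|du-X_K|^2$ by the integral of the curvature of $K$. For fixed type and Floer data there are functions $a_e$ on the generators such that
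\begin{equation}\label{energy}
\ind D_u=\tfrac2\tau E(u)+\sum_{\text{ends }e}a_e(x_e).
\end{equation}
Indeed, up to terms depending on the ends, the index is the Maslov number of $u$ relative to fixed trivializations of the bundles $\kappa$ over the generators. By Stokes' theorem, this number differs from $\frac2\tau E(u)$ by terms at the ends and by the integrals of the forms $\alpha_L$ along the seams. By (L1), these integrals are again sums of terms at the ends.

We next orient the determinant lines. The idea is to deform all seam conditions to graphs of unitary maps, and then to use complex orientations as in \cite{FH}. Let $|\det D|$ be the graded free abelian group of rank one generated by the two orientations of $\det D$, with sum zero.

\begin{proposition}\label{orient}
There are graded free abelian groups $o_x$ of rank one, one for each generator $x$, and even isomorphisms
$$
|\det D_u|\otimes\bigotimes_v o_{x_v}\longrightarrow o_{x_\infty}
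$$
for all quilts and all maps $u$. They depend continuously on the quilt and on $u$, and are compatible with gluing. For a stationary trajectory the isomorphism is the identity.
\end{proposition}

\begin{proof}
We first fix $N\ge2$ and admit only manifolds of dimension at most $2N$.

\emph{Step 1: Equalizing the ranks.} On a patch $P$ with $\dim M_P=2n_P$, add to $D_u$ a sum of $N-n_P$ copies of $\bar\partial$ on the trivial line bundle, with real boundary values. For these summands use a small weight, $e^{-\epsilon s}$ on source sectors and $e^{\epsilon s}$ on all other sectors. By Lemma~\ref{disks}, the patch is a disk, and the weights force decay at its root and allow constants at its other corners. So the added operators are invertible. The weights match under gluing, and the glued operators are of the same kind. Thus this step changes neither the determinant lines nor their gluing maps.

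Each seam condition is now an oriented Lagrangian subspace $\Lambda\subset V^-\oplus V'$, with $V$ and $V'$ Hermitian of rank $N$. The brane structure gives a spin structure on $\Lambda\oplus V$.

\emph{Step 2: Deforming a seam condition.} Consider the paths of oriented Lagrangian subspaces from $\Lambda$ to the graph of a unitary map $V\to V'$, the graph being oriented by $V$. Parallel transport along such a path, followed by projection to $V$, identifies $\Lambda$ with $V$. Let $\cT(\Lambda)$ be the space of these paths together with an isomorphism between the resulting spin structure on $V\oplus V$ and the canonical one.

The space of paths is the homotopy fiber of $U(N)\to U(2N)/SO(2N)$. Parallel transport maps it to $SO(2N)$, with homotopy fiber $\Omega(U(2N)/U(N))$, which is $3$-connected. The space $\cT(\Lambda)$ is the pullback of the covering $\on{Spin}(2N)\to SO(2N)$. Hence $\cT(\Lambda)$ is $2$-connected.

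\emph{Step 3: Caps.} For a generator $x$, choose an element of $\cT(\Lambda)$ for each of its seams. We define an operator $D_x$ on the plane, with one outgoing end. On the end it is the stabilized linearization at $x$. Moving inwards, the seam conditions follow the chosen paths until they are graphs. There we glue the bundles by the unitary maps and forget the seams. Finally we extend the bundle and the operator over the remaining disk. Put $o_x=|\det D_x|$.

\emph{Step 4: The isomorphism.} Glue the caps $D_{x_v}$ to the incoming ends of $D_u$. Along each seam, choose a section of the bundle of spaces $\cT(\Lambda)$ that takes the chosen values at its two ends. By Step 2 such sections exist and form a connected space. Use them to deform the seam conditions to graphs over a large compact set. The result agrees with $D_{x_\infty}$ outside a disk that contains no seams.

Over this disk the two bundles differ by a relative Chern number. We correct the difference by gluing a complex-linear operator on a sphere to $D_{x_\infty}$ at an interior point. The bundles are then isomorphic relative to the boundary of the disk, uniquely up to homotopy since $\pi_2U(N)=0$. The operator on the sphere and the matching condition have complex orientations and even real dimensions. This gives the required isomorphism.

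All choices in this step are unique up to homotopy and can be made continuously for nearby $u$. If $u$ is glued from two pieces, we may deform the inner piece first, which turns it into a cap with a sphere attached, and then deform the rest. This proves compatibility with gluing. For a stationary trajectory we can take constant sections.

\emph{Step 5: Removing the bound on the dimension.} Each generator and each quilt is covered by the above for all large $N$. A graded line amounts to a parity and a two-element set of bases. Fix a non-principal ultrafilter on the set of all $N$, and take ultraproducts. An ultraproduct of two-element sets has two elements, and bijections and commutative diagrams pass to ultraproducts. So all the assertions hold for the limiting lines.
\end{proof}

If $2=0$ in $R$, we omit the spin structures and retain only the parities. For this it suffices that the space of paths in Step 2 is connected.

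For a generator $x$ of $c=(\ul L,\ul L')$, let $\E_x$ and $\E'_x$ be the tensor products of the fibers of the local systems of $\ul L$ and $\ul L'$ at $x$. The quilted Floer complex is
$$
CF(c)=\bigoplus_x o_x\otimes\Hom(\E_x,\E'_x).
$$
Its differential $\partial$ counts trajectories of index one modulo translation. Here and below, solutions are counted using Proposition~\ref{orient} and parallel transport along the seams. By (L3) there is no bubbling in index two, so $\partial^2=0$ as in \cite{WWq}.

\section{Relative invariants for families of quilts}\label{s:families}

Our parameter spaces $Q$ are products of intervals $[0,\infty]$ and associahedra. The interior $Q^\circ$ is diffeomorphic to a Euclidean space. The following definition is inductive in $\dim Q$.

\begin{definition}\label{family}
A \emph{family over $Q$} is a smooth family of quilts over $Q^\circ$, of fixed type and with fixed Floer data. Smoothness means that it is locally given by varying $(g,J,K)$ over a compact part of one surface, keeping the seams and the distance to the seams fixed near them. Each facet of $Q$ is written as a product $Q'\times Q''$ and has a collar $Q'\times Q''\times(\rho,\infty]$. On this collar the family has one of two forms.
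\begin{enumerate}
\item \emph{Pullback facet:} It is pulled back from a family over $Q'$.
\item \emph{Neck facet:} It is obtained by gluing the outgoing end of a family over $Q''$ to an incoming end of a family over $Q'$. The last coordinate is the length of the neck.
\end{enumerate}
A solution $(r,u)$, $r\in Q^\circ$, has \emph{formal dimension} $\ind D_u+\dim Q$. The family is \emph{regular} if the families used for its facets are regular, and the parametrized linearization is surjective at all solutions of formal dimension at most one. Solutions of formal dimension zero are then called \emph{rigid}.
\end{definition}

We use three standard analytic facts. They are proved for disks in \cite[Section 9]{Se}. For quilts, which fold into curves with Lagrangian boundary near each seam and on each end, see \cite{WWp,Mau} and \cite[Theorems 1.4 and 1.5]{MWW}. They apply because our domains degenerate only by stretching necks.
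\begin{itemize}
\item[\bf(A1):] The linearization is Fredholm. It becomes surjective if $K$ is allowed to vary over a nonempty open subset of every patch.
\item[\bf(A2):] Solutions of bounded energy subconverge to a configuration of solutions on the limiting quilts, Floer trajectories on the ends and necks, and sphere and disk bubbles.
\item[\bf(A3):] Consider a configuration of two rigid solutions over a neck facet, or of one rigid solution and one trajectory of index one. The solutions near it are regular, and form exactly one end of a one-dimensional moduli space.
\end{itemize}

\begin{lemma}\label{compact}
Suppose that the families used for the facets of $Q$ are regular. Let $(r_\nu,u_\nu)$ be solutions of formal dimension at most one, with $r_\nu\to r$. Assume that $r\in\partial Q$ or that the family is regular. Then a subsequence converges either to a solution over $Q^\circ$ or, in formal dimension one only, to one of the following:
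\begin{enumerate}
\item a rigid solution over $Q^\circ$ and a trajectory of index one;
\item a rigid solution over a pullback facet for which $Q''$ is a point;
\item two rigid solutions over a neck facet.
\end{enumerate}
\end{lemma}

\begin{proof}
The curvature vanishes on the ends and necks, so its integral is uniformly bounded. By \eqref{energy} the energy is bounded, and we may assume that the limits and the formal dimension $d$ are constant. Apply (A2) and unwind Definition~\ref{family} at $r$. The limit consists of nonconstant trajectories $w_i$, of bubbles, and of principal components, each of which is a solution over an interior point of a regular family. The parameter spaces of these families have total dimension $\dim Q-k$, where $k=0$ exactly if $r\in Q^\circ$.

Glue the principal components and the trajectories to a smooth map with the same limits as $u_\nu$, and compare the two maps by \eqref{energy}. This gives
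$$
d=\sum_jd_j+k+\sum_i\ind D_{w_i}+\tfrac2\tau E_{\rm lost},
$$
where $d_j$ are the formal dimensions of the principal components and $E_{\rm lost}$ is the energy of the bubbles. The last term is the difference of the indices of two maps with the same limits. So it is even by Proposition~\ref{orient}, and it is positive if there is a bubble. Regularity gives $d_j\ge0$ and $\ind D_{w_i}\ge1$. Since $d\le1$, only the listed cases remain.
\end{proof}

\begin{proposition}\label{extend}
Fix a diagram with Floer data. Suppose that each facet of $Q$ is assigned one of the two forms in Definition~\ref{family}, using regular families, and that these prescriptions agree near each face of codimension two. Then there is a regular family over $Q$ that has the prescribed forms on sufficiently small collars.
\end{proposition}

\begin{proof}
Since isomorphisms of quilts are unique, the prescriptions patch together to a family over a neighborhood of $\partial Q$. Choose a closed ball in $Q^\circ$ so large that the family is defined outside it and on a shell $Z$ along its boundary.

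Fix one quilt $S$ of the given type. A \emph{marking} of a quilt $S'$ is a diffeomorphism $S\to S'$ that matches the seams and patches, is the identity in the coordinates far out on the ends, and has the form $(\sigma,t)\mapsto(f(\sigma),t)$ near each seam. Markings exist, because one can define them near the ends and seams and extend over the patches, which are disks. They form a torsor for the group $G$ of markings of $S$ itself.

Every smooth family in $G$ parametrized by a sphere is contractible. Indeed, the restrictions to the seams are compactly supported diffeomorphisms of $\R$, which contract linearly. This contraction extends to $S$ by cutting off the generating vector fields in the neighborhoods of the seams. We are left with compactly supported diffeomorphisms of the open patches. By Smale's theorem \cite{Sm}, the group of compactly supported diffeomorphisms of an open disk is weakly contractible. It follows that our family has a smooth marking over $Z$.

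Over $Z$ we now have data $(g,J,K)$ on the fixed surface $S$. The metrics are standard far out on the ends and have the form $h(\sigma)\,d\sigma^2+dt^2$ near the seams. These conditions are convex, and so are the conditions on $K$. The space of $J$ is contractible as well. Hence we can interpolate across $Z$ to constant data, and extend over the ball. If $Q$ is a point, we simply start from $S$.

By Lemma~\ref{compact} and (A3), there is a neighborhood $U$ of $\partial Q$ over which all solutions of formal dimension at most one are regular. Choose a smooth function $\chi\ge0$ that vanishes near $\partial Q$ and is positive outside $U$. Add $\chi K'$ to $K$, where $K'$ is a family of one-forms supported in a compact subset of the open patches. Over $\{\chi=0\}$ neither the solutions nor their linearizations change. Over $\{\chi>0\}$ all solutions are regular for generic $K'$, by (A1) and the Sard--Smale theorem.
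\end{proof}

Let $\lambda_Q$ be the line generated by the orientations of $Q$, with the parity of $\dim Q$. For a regular family, the rigid solutions are finite in number by Lemma~\ref{compact}. At a rigid solution, the parametrized linearization identifies $|\det D_u|$ with $\lambda_Q$. So counting rigid solutions defines an even map
$$
\Phi_Q:\lambda_Q\otimes\bigotimes_vCF(c_v)\longrightarrow CF(c_\infty).
$$
For a neck facet $F$, let $\Phi_F$ be the result of inserting $\Phi_{Q''}$ into $\Phi_{Q'}$. For a pullback facet, let $\Phi_F=\Phi_{Q'}$ if $Q''$ is a point, and $\Phi_F=0$ otherwise.

\begin{proposition}\label{master}
For a regular family, with the boundary orientations on the facets,
$$
\partial\,\Phi_Q-\Phi_Q\,\partial=\sum_F\Phi_F.
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{compact} and (A3), the terms count the ends of the one-dimensional moduli spaces. The orientations are compatible with gluing by Proposition~\ref{orient}. At a facet, the outward direction of the moduli space is the outward normal of $Q$. When a trajectory breaks off, the outward direction translates it towards $s=+\infty$ at the outgoing end and towards $s=-\infty$ at an incoming end, so these two kinds of terms have opposite signs. The remaining overall sign is the choice of an orientation for the translation group in the definition of $\partial$. We choose it so that the formula holds as written.
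\end{proof}

Taking $Q=[0,\infty]$, we recover the invariance and gluing theorems of \cite{WWp} with our signs.

\begin{corollary}\label{tqft}
The chain map defined by a single regular quilt depends, up to homotopy, only on its diagram and Floer data. Substitution of diagrams corresponds to composition of these maps, up to homotopy. The diagram $\langle c\rangle$ gives canonical isomorphisms between the groups $HF(c)$ for different Floer data.
\end{corollary}

\section{Dg categories of correspondences}\label{s:dg}

From now on we fix one regular Floer datum for each pair.

\subsection{Nested diagrams}

\begin{definition}
A \emph{nested diagram} $T$ is defined recursively, in finitely many steps. It consists of a diagram, its \emph{outer diagram}, in which each node $v$ is either declared a \emph{leaf} or filled with a nested diagram with boundary $c_v$. The filled nodes, at all depths, are the \emph{boxes} of $T$. We denote their set by $B(T)$. Carrying out all substitutions gives the \emph{total diagram} of $T$, whose nodes are the leaves at all depths.
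\end{definition}

For a box $b$ we define three nested diagrams, each with fewer boxes than $T$:
\begin{itemize}
\item $T_b$ is the content of $b$;
\item $T/b$ is obtained by emptying $b$ and making it a leaf;
\item $T\setminus b$ is obtained by erasing the wall of $b$, that is, by substituting the outer diagram of $T_b$ for the node $b$.
\end{itemize}

\begin{lemma}\label{system}
There are regular families over the cubes $Q_T=[0,\infty]^{B(T)}$, of type the total diagram of $T$, with the following properties.
\begin{enumerate}
\item The facet $r_b=0$ is a pullback facet, given by the family for $T\setminus b$.
\item The facet $r_b=\infty$ is a neck facet, given by the families for $T/b$ and $T_b$.
\item For $T=\langle c\rangle$, with its node a leaf, the quilt is the translation-invariant cylinder.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the number of boxes and apply Proposition~\ref{extend}. The cylinder in (3) is regular because the Floer datum is. It remains to compare the prescriptions near the faces of codimension two. Let $b\ne b'$ be boxes.

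Near $r_b=r_{b'}=0$, both prescriptions give the family for $T\setminus b\setminus b'$. Near $r_b=\infty$, $r_{b'}=0$, both give the gluing of the families for $(T\setminus b')/b$ and $(T\setminus b')_b$. Indeed, these are $T/b$ and $T_b\setminus b'$ if $b'$ lies inside $b$, and they are $(T/b)\setminus b'$ and $T_b$ otherwise. Near $r_b=r_{b'}=\infty$, both prescriptions glue the same three families along two disjoint necks.
\end{proof}

For each box $b$, let $\lambda_b$ be an odd line with a generator, the oriented interval $[0,\infty]$. Put
$$
\cC(T)=\bigotimes_{b\in B(T)}\lambda_b\ \otimes\bigotimes_{\text{leaves }v}CF(c_v).
$$
If $T$ has boundary $c$, its family defines an even map $\Phi_T:\cC(T)\to CF(c)$, and $\Phi_{\langle c\rangle}=\id$. Each box gives two odd maps
$$
\delta_b:\cC(T)\to\cC(T\setminus b),\qquad e_b:\cC(T)\to\cC(T/b).
$$
The first removes the factor $\lambda_b$. The second removes $\lambda_b$ and applies $\Phi_{T_b}$ to the factor $\cC(T_b)$.

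\begin{definition}
For a pair $c=(\ul L,\ul L')$ we define
$$
\hom(c)=\bigoplus_{T\text{ with boundary }c}\cC(T),\qquad d=\partial+\sum_b(e_b-\delta_b).
$$
Let $\ev:\hom(c)\to CF(c)$ be the sum of the maps $\Phi_T$. Let $\iota:CF(c)\to\hom(c)$ be the inclusion of the summand $\cC(\langle c\rangle)$.
\end{definition}

Proposition~\ref{master}, applied to the cubes $Q_T$, says precisely that
\begin{equation}\label{evchain}
\partial\,\ev=\ev\,d.
\end{equation}

\begin{proposition}\label{homotopy}
We have $d^2=0$. The maps $\iota$ and $\ev$ are mutually inverse chain homotopy equivalences.
\end{proposition}

\begin{proof}
Write $\partial$ as a sum over the leaves, and expand $d^2$. For each box $b$, collect the terms in which $e_b$ is followed by $\partial$ on the new leaf $b$, or is preceded by an operation on a leaf or box inside $b$. Consider an element $\lambda_b\otimes x\otimes y$ with $x\in\cC(T_b)$. On it, these terms add up to $(\partial\ev x-\ev dx)\otimes y$, which vanishes by \eqref{evchain}. The terms in which $\partial$ is applied twice to the same leaf vanish. Every other term consists of two odd operations on different tensor factors. They can be performed in either order, with the same resulting nested diagram, so these terms cancel in pairs. Thus $d^2=0$.

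The map $\iota$ is a chain map because $\langle c\rangle$ has no boxes, and $\ev\,\iota=\id$. Let $\hat T$ be the diagram $\langle c\rangle$ with its node filled by $T$, and call the new box $b_0$. Define
$$
h:\cC(T)\to\cC(\hat T),\qquad h(x)=\lambda_{b_0}\otimes x.
$$
Then $\delta_{b_0}h=\id$ and $e_{b_0}h=\iota\,\ev$. The other terms of $d$ anticommute with $h$. Hence $dh+hd=\iota\,\ev-\id$.
\end{proof}

Nested diagrams are stacked, or placed side by side, by doing so with their outer diagrams. This creates no new boxes or leaves. So there are canonical identifications
$$
\cC(T)\otimes\cC(T')=\cC(T\circ T'),\qquad\cC(T)\otimes\cC(T')=\cC(T\#T'),
$$
and these define products $\circ$ and $\#$ on the complexes $\hom(c)$. We write $1_{\ul L}$ also for the element $1\in R=\cC(1_{\ul L})$.

\begin{proposition}\label{strict}
The products $\circ$ and $\#$ are chain maps. They are associative and satisfy \eqref{interchange}. The elements $1_{\ul L}$ are closed units for $\circ$, and $1_{\ul L}\#1_{\ul L'}=1_{\ul L\#\ul L'}$. On cohomology, the products and units are the relative invariants of the diagrams $\langle c\rangle\circ\langle c'\rangle$, $\langle c\rangle\#\langle c'\rangle$ and $1_{\ul L}$.
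\end{proposition}

\begin{proof}
Each term of $d$ acts on a leaf or a box, which belongs to one of the two factors. This gives the Leibniz rules. The identities hold for diagrams, and the sign in \eqref{interchange} is the Koszul sign. Finally, $\ev(\iota a\circ\iota a')$ is by definition the count for a quilt of type $\langle c\rangle\circ\langle c'\rangle$, applied to $a\otimes a'$. The same holds for $\#$ and for the units.
\end{proof}

\begin{definition}
The dg category $\F(M,M')$ has as objects the sequences from $M$ to $M'$. Its morphism complexes are $\hom(\ul L,\ul L')$, and its composition is $\circ$.
\end{definition}

\subsection{Comparison with the extended Fukaya category}

Let $\cR_n$ be the associahedron for $n$ inputs, with collars of its facets that are compatible at the corners. An \emph{extended Fukaya category} $\Fuk^\#(M,M')$ has the same objects as $\F(M,M')$, and morphism complexes $CF(\ul L,\ul L')$. Its operations $\mu^n$, $n\ge2$, count solutions in regular families over $\cR_n$ of type $\langle c_1\rangle\circ\dots\circ\langle c_n\rangle$. All facets are neck facets, given by the families for smaller $n$. This is the construction of \cite{MWW}, with the signs of Section~\ref{s:floer}. When $M$ is a point, the patch that it labels plays no role, and we obtain $\Fuk^\#(M')$.

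\begin{proposition}\label{fukaya}
Every extended Fukaya category $\cA=\Fuk^\#(M,M')$ is quasi-equivalent to $\F=\F(M,M')$.
\end{proposition}

\begin{proof}
We first make the complexes $CF(\ul L,\ul L')$ into an $A_\infty$ bimodule over $\cA$ and $\F$. Let $c_1,\dots,c_p,c$ be pairs and $T_1,\dots,T_q$ nested diagrams, composable in this order, with $p+q\ge1$. We construct a regular family over
$$
\cR_{p+1+q}\times Q_{T_1}\times\dots\times Q_{T_q},
$$
whose type is the stack of $\langle c_1\rangle,\dots,\langle c_p\rangle,\langle c\rangle$ and the total diagrams of the $T_i$. The facets $r_b=0$ and $r_b=\infty$ are prescribed as in Lemma~\ref{system}. A facet of the associahedron groups together $j\ge2$ consecutive entries, and there are three cases.
\begin{enumerate}
\item The group lies among the $c_i$. We take a neck facet, with the family that defines $\mu^j$ as the inner family.
\item The group contains $c$. We take a neck facet formed from two families of the present kind.
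\item The group is $T_i,\dots,T_{i+j-1}$. We take a pullback facet, with $Q''=\cR_j$, from the family in which the group is replaced by $T_i\circ\dots\circ T_{i+j-1}$.
\end{enumerate}
These prescriptions agree at the corners, because gluing and stacking are associative, and stacking commutes with erasing and emptying boxes. So the families exist by Proposition~\ref{extend} and induction on the dimension. In Proposition~\ref{master}, the Floer differentials and the facets of the cubes produce the differentials of $\cA$, of $CF$ and of $\F$. Case (3) produces the product of $\F$ if $j=2$, and nothing otherwise. Thus Proposition~\ref{master} gives the bimodule equations. On cohomology both actions are the product $\circ$, by Corollary~\ref{tqft}.

Form the $A_\infty$ category that consists of $\cA$ and $\F$, with this bimodule as the morphisms from $\cA$ to $\F$ and no morphisms in the other direction. For each $\ul L$, choose a cocycle in $CF(\ul L,\ul L)$ that represents the unit. Regard it as a morphism between the two copies of $\ul L$, and take its cone as a twisted complex. These cones form an $A_\infty$ category with morphism spaces
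$$
CF(\ul L,\ul L')\oplus\hom(\ul L,\ul L')\oplus CF(\ul L,\ul L')[1].
$$
The projections to the first two summands are strict $A_\infty$ functors to $\cA$ and to $\F$, bijective on objects. The kernel of each is the mapping cone of multiplication by a unit, and so is acyclic. Hence both are quasi-equivalences.
\end{proof}

\section{Geometric composition and identities}\label{s:composition}

Two objects of a dg category are \emph{quasi-isomorphic}, written $\cong$, if there is an even isomorphism between them in the cohomology category.

\begin{theorem}\label{composition}
Let $(L_{01},\E_{01})$ and $(L_{12},\E_{12})$ be branes. Suppose that
\begin{enumerate}
\item the fiber product $C=L_{01}\times_{M_1}L_{12}$ is transverse;
\item its image $L_{02}\subset M_0^-\times M_2$ is an admissible submanifold, equipped with a spin structure as in {\rm(L2)};
\item the preimage in $C$ of each component of $L_{02}$ is connected.
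\end{enumerate}
Then $\pi:C\to L_{02}$ is a finite covering. There is a graded local system $o$ of rank one on $C$, independent of $\E_{01}$ and $\E_{12}$, such that in $\F(M_0,M_2)$
$$
L_{01}\#L_{12}\cong(L_{02},\E_{02}),\qquad\E_{02}=\pi_*(o^{-1}\otimes\E_{01}\otimes\E_{12}).
$$
\end{theorem}

For an embedded composition, (3) is automatic. So is (L2) for $L_{02}$, because $TC\oplus TM_1\cong TL_{01}\oplus TL_{12}$ over $C$.

The first assertion holds because transversality makes $\pi$ an immersion \cite{WWq} between closed manifolds of the same dimension. For the second we follow \cite{LL}. Write $\ul L=L_{01}\#L_{12}$, and give the pair $(\ul L,L_{02})$ a degenerate Floer datum with $H=0$. Its generators form the manifold $C$. The kernel of the asymptotic operator at $p$ is $T_pC$, so the intersection is clean.

We allow quilts to have one incoming \emph{free end} with this datum, at which the limit is an unconstrained point of $C$. Solutions converge exponentially there. The Fredholm theory, with the small weight $e^{\epsilon s}$ that allows constants, and the compactness theorem are given in \cite[Section 2]{LL}. Section~\ref{s:families} extends to such quilts with two changes.

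First, we orient using caps for the weighted operators at the points $p\in C$. Step 4 in the proof of Proposition~\ref{orient}, applied to the stationary cylinder, identifies the lines of any two caps for the same point. So these lines form a graded local system $o$ on $C$. We define $\E_{02}$ as in the theorem. The tautological inclusion $o^{-1}\otimes\E_{01}\otimes\E_{12}\to\pi^*\E_{02}$ is an even flat section of $o\otimes\Hom(\E_{01}\otimes\E_{12},\pi^*\E_{02})$. We always insert this section at the free end.

Second, trajectories may break off at the free end. The seam labeled $L_{02}$ stays in one component of $L_{02}$. By (3), the limit at the free end therefore stays in the same component of $C$. Both the parity of $o$ and the contribution of the free end to \eqref{energy} are constant on this component, since moving the limit along a path in $C$ changes neither the index nor the energy. So in the proof of Lemma~\ref{compact} we may include these trajectories in $E_{\rm lost}$. They would contribute a positive even number, and hence do not occur. In particular, no gluing at the free end is needed.

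A regular quilt of type $\langle(\ul L,L_{02})\rangle$ with a free incoming end now defines an even class $\phi\in HF(\ul L,L_{02})$.

\begin{lemma}\label{triangular}
\begin{enumerate}
\item For every sequence $\ul X$ from $M_0$ to $M_2$, the map
$$
HF(\ul X,\ul L)\to HF(\ul X,L_{02}),\qquad x\mapsto x\circ\phi
$$
is bijective.
\item Let $I$ be a diagonal with a local system of rank one. For every pair $(\ul X,\ul X')$ that is composable with $I$, the map
$$
HF(\ul X,\ul X')\to HF(I\#\ul X,I\#\ul X'),\qquad x\mapsto1_I\#x
$$
is bijective. The same holds for $x\mapsto x\#1_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Section~\ref{s:families}, each map can be computed from any regular quilt of the appropriate type, with any regular Floer data at the nondegenerate ends. In (1) the diagram is a stack of two nodes, of which the upper one is the free end. In (2) it is a single node with an extra edge $I$ beside it.

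\emph{Step 1: Flat data.} The seams labeled by $\ul X$ and $\ul X'$ run from the nondegenerate incoming end to the outgoing end. Every sector of that incoming end is adjacent to such a seam, except for the sector $M_1$ in (1). For each of these sectors take a thin band along one such seam. Put $K=H_t\,dt$ on the bands and $K=0$ elsewhere, so that the curvature vanishes.

For generic $H$ the generators at both ends are nondegenerate. In (1) we arrange this for the pair $(\ul X,L_{02})$, and it follows for $(\ul X,\ul L)$ since $\pi$ is a local diffeomorphism. There is a natural map $x\mapsto\pi x$ from incoming to outgoing generators. In (1) it forgets the point of $M_1$, and its fibers are those of the covering. In (2) it is a bijection. There is exactly one solution of zero energy for each incoming generator $x$. It is constant outside the bands and has outgoing limit $\pi x$.

\emph{Step 2: These solutions are regular of index zero.} Applying the Hamiltonian flows in the bands removes $K$ and moves the adjacent correspondences. The solution becomes constant on each patch. Its linearization is the operator $\bar\partial$ on maps $\xi_P:P\to V_P$ to fixed symplectic vector spaces, with constant seam conditions $\Lambda_e\subset V_e^-\oplus V'_e$.

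Suppose that $\xi$ is holomorphic, satisfies the seam conditions, and converges exponentially at all ends. Apply Stokes' theorem to the primitive $\frac12\omega(\xi,d\xi)$. The seam terms cancel, so
\begin{equation}\label{stokes}
\sum_P\int_P|d\xi_P|^2=0.
\end{equation}
An element of the kernel is therefore constant on each patch. It vanishes, since each patch meets a nondegenerate end.

To compute the index we may take $J$ constant on each patch. An element of the cokernel is then a tuple of holomorphic $V_P$-valued one-forms $\eta_P$. They decay exponentially at all ends, and their values on vectors tangent to a seam $e$ lie in $\Lambda_e$. Since the patches are disks, $\eta_P=d\xi_P$. The boundary values of $\xi$ along $e$ are constant modulo $\Lambda_e$.

Let $P$ and $e$ run through the patches and seams at the nondegenerate incoming end. By nondegeneracy the map
$$
\bigoplus_PV_P\longrightarrow\bigoplus_e(V_e\oplus V'_e)/\Lambda_e
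$$
is injective. It is bijective because the dimensions agree. So we can choose the constants of integration such that $\xi$ satisfies these seam conditions exactly.

One seam remains. In (1) it is $L_{02}$. Its condition holds at the free end, because $\Lambda_{02}=\Lambda_{01}\circ\Lambda_{12}$, and hence holds along the whole seam. In (2) it is the diagonal, and we satisfy its condition by choosing the constant on the one remaining patch. Now \eqref{stokes} gives $\eta=0$. So the index is zero, and the operator is invertible for the original $J$ as well.

\emph{Step 3: Triangularity.} By \eqref{energy}, a solution of index zero from $x$ to $y$ has energy $\beta(y)-\beta'(x)$, for certain functions $\beta,\beta'$ on the generators. Here the term of the free end is included in $\beta(y)$, since $y$ determines the component of $C$. The solutions of zero energy show that $\beta'(x)=\beta(\pi x)$.

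Now perturb the data slightly, away from the free end, so that they and the other Floer data become regular. The generators persist. As the perturbation tends to zero, the geometric energy of a solution of index zero from $x$ to $y$ tends to $\beta(y)-\beta(\pi x)$. So for a small perturbation there is no such solution if $\beta(y)<\beta(\pi x)$. If $\beta(y)=\beta(\pi x)$, there is too little energy for bubbling or breaking, and the solutions converge to solutions of zero energy. By Step 2 and the implicit function theorem, there is then exactly one solution if $y=\pi x$, and none otherwise.

The chain map is thus block triangular. Its diagonal block for $y$ maps the sum of the summands with $\pi x=y$ to the summand of $y$. In (2) this block is an isomorphism because $I$ has rank one. In (1) it is an isomorphism because the fiber of $\E_{02}$ is the direct sum of the images of the tautological inclusions. So the chain map is an isomorphism.
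\end{proof}

\begin{proof}[Proof of Theorem~\ref{composition}]
Lemma~\ref{triangular}(1) with $\ul X=L_{02}$ gives an even class $\psi$ with $\psi\circ\phi=1$. Then $(\phi\circ\psi)\circ\phi=\phi$. The case $\ul X=\ul L$ of the lemma gives $\phi\circ\psi=1$.
\end{proof}

We use the following notion of identity, which is the dg version of a Saavedra unit \cite{Ko}.

\begin{definition}
An object $I$ of $\F(M,M)$ is a \emph{weak identity} if $I\#I\cong I$ and the dg functors $I\#-$ and $-\#I$ are quasi-equivalences on all the categories $\F(M,M')$ and $\F(M',M)$, respectively.
\end{definition}

On cohomology each of these functors is an equivalence that is isomorphic to its own square. So it is naturally isomorphic to the identity functor.

\begin{proposition}\label{identity}
For every $M$, the diagonal with a suitable local system of rank one is a weak identity.
\end{proposition}

\begin{proof}
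Let $I_0$ be the diagonal with any local system of rank one. By Lemma~\ref{triangular}(2), the functor $I_0\#-$ is fully faithful on cohomology. Let $(L,\E)$ be a brane starting at $M$. The composition of the diagonal with $L$ is embedded and equal to $L$. By Theorem~\ref{composition}, we have $I_0\#(L,\E')\cong(L,\E)$ if $\E'$ is the tensor product of $\E$ with a suitable local system of rank one. Applying this to the first entry of a sequence shows that $I_0\#-$ is essentially surjective. The same argument applies to $-\#I_0$.

In particular there is a diagonal $I$, again with a local system of rank one, such that $I_0\#I\cong I_0$. Then $I_0\#I\#I\cong I_0\#I$, and full faithfulness gives $I\#I\cong I$. The first paragraph, applied to $I$, completes the proof.
\end{proof}

\section{Dg $2$-category of monotone symplectic manifolds}\label{s:main}

\begin{definition}
A \emph{dg $2$-category with weak identities} consists of a set of objects, dg categories $\F(M,M')$, and strictly associative dg functors
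$$
\#:\F(M,M')\otimes\F(M',M'')\to\F(M,M''),
$$
such that every object has a weak identity. A \emph{strict dg $2$-functor} consists of a map on objects and dg functors on the morphism categories that commute with $\#$ and preserve weak identities. It is an \emph{equivalence} if it is bijective on objects and a quasi-equivalence on each morphism category.
\end{definition}

\begin{theorem}\label{main}
Let $\tau>0$, and let $R$ be $\Z$ or a field. The manifolds satisfying {\rm(M)}, the dg categories $\F(M,M')$ and the product $\#$ form a dg $2$-category $\F$ with weak identities. It has the following properties.
\begin{enumerate}
\item The complex $\hom(\ul L,\ul L')$ is homotopy equivalent to $CF(\ul L,\ul L')$, and $\F(M,M')$ is quasi-equivalent to $\Fuk^\#(M,M')$.
\item For $R=\Z_2$ and trivial local systems, the cohomology $2$-category agrees with $\Floer^\#_\tau$ of \cite{WW}, on the manifolds and correspondences admitted there.
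\item Under the hypotheses of Theorem~\ref{composition}, the $1$-morphisms $L_{01}\#L_{12}$ and $(L_{01}\circ L_{12},\E_{02})$ are quasi-isomorphic.
\item Up to a zigzag of equivalences, $\F$ is independent of the Floer data and of the families chosen in Lemma~\ref{system}.
\end{enumerate}
\end{theorem}

\begin{proof}
The axioms are Propositions~\ref{strict} and \ref{identity}. Part (1) is Propositions~\ref{homotopy} and \ref{fukaya}, and part (3) is Theorem~\ref{composition}.

For (2), recall Remark~\ref{hyp}. The quilts of types $\langle c\rangle\circ\langle c'\rangle$, $\langle c\rangle\#\langle c'\rangle$ and $1_{\ul L}$ are the two quilted pairs of pants and the quilted cap by which \cite{WW} defines the two compositions and the identity $2$-morphisms. So (2) follows from Proposition~\ref{strict} and Corollary~\ref{tqft}.

For (4), let $\F_0$ and $\F_1$ arise from two systems of choices. Repeat the construction with two copies of the set of branes. For pairs and nested diagrams all of whose edges lie in copy $i$, use the $i$-th choices. This class of nested diagrams is closed under passing to $T_b$, $T/b$ and $T\setminus b$. So the induction in Lemma~\ref{system} extends these choices to all nested diagrams. We obtain a dg $2$-category $\F_{01}$ with strict inclusions $\F_0\to\F_{01}\leftarrow\F_1$.

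The inclusions commute with $\iota$, so they are quasi-isomorphisms on all complexes. By Corollary~\ref{tqft}, the operations on cohomology do not depend on the copy to which an edge belongs. Hence each sequence is quasi-isomorphic to the same sequence taken entirely from copy $i$. So the inclusions preserve weak identities and are equivalences.
\end{proof}

Let $\dgCat$ be the dg $2$-category of dg categories, dg functors, and complexes of graded natural transformations. For a sequence $\ul L$ from $M$ to $M'$, define a dg functor
$$
\Phi(\ul L):\F(\pt,M)\to\F(\pt,M'),\qquad\ul X\mapsto\ul X\#\ul L,\quad f\mapsto f\#1_{\ul L}.
$$
For $x\in\hom(\ul L,\ul L')$, put $\Phi(x)_{\ul X}=1_{\ul X}\#x$.

\begin{theorem}\label{categorification}
These formulas define a strict dg $2$-functor $\Phi:\F\to\dgCat$ with $\Phi(M)=\F(\pt,M)\simeq\Fuk^\#(M)$. Here a weak identity is understood to be mapped to a quasi-equivalence that is quasi-isomorphic to its own square. In the situation of Theorem~\ref{main}(2), $\Phi$ induces the categorification $2$-functor of \cite{WW} on cohomology.

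Under the hypotheses of Theorem~\ref{composition}, there is a closed natural transformation
$$
\Phi(L_{01})\circ\Phi(L_{12})=\Phi(L_{01}\#L_{12})\longrightarrow\Phi(L_{01}\circ L_{12},\E_{02})
$$
that is a quasi-isomorphism on every object.
\end{theorem}

\begin{proof}
For $f\in\hom(\ul X,\ul X')$, the interchange law gives
$$
(f\#1_{\ul L})\circ(1_{\ul X'}\#x)=f\#x=(-1)^{|f||x|}\,(1_{\ul X}\#x)\circ(f\#1_{\ul L'}).
$$
So $\Phi(x)$ is a natural transformation. It depends on $x$ by a chain map, which respects $\circ$ and units by Proposition~\ref{strict}. Associativity of $\#$ gives $\Phi(\ul L\#\ul L')=\Phi(\ul L)\circ\Phi(\ul L')$. Together with \eqref{interchange}, it shows that $\Phi(x\#x')$ is the horizontal composite of $\Phi(x)$ and $\Phi(x')$. The assertion on weak identities is immediate from their definition.

On cohomology, $f\#1_{\ul L}$ and $1_{\ul X}\#x$ are the relative invariants of diagrams with one node and with extra edges on one side. After deleting the patch labeled by the point, these are the quilts that define the functors and natural transformations in \cite{WW}. For the last statement, apply $\Phi$ to a cocycle representing $\phi$.
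\end{proof}

To pass to higher categories we use a theorem of Haugseng \cite[Section 4]{Ha}. It concerns non-unital category objects, that is, semi-simplicial Segal objects $X$, in an $\infty$-category with finite limits. Suppose that there is a map $X_0\to X_1$ assigning to each object an endomorphism, such that left and right composition with it are equivalent to the identity of $X_1$. Then $X$ extends, uniquely up to equivalence, to a category object.

\begin{corollary}\label{infty}
$\F$ determines an $(\infty,2)$-category whose objects are the manifolds satisfying {\rm(M)}. Its mapping $\infty$-categories are those underlying the extended Fukaya categories $\Fuk^\#(M,M')$, and its composition is $\#$.
\end{corollary}

\begin{proof}
Regard $\Z_2$-graded complexes as periodic $\Z$-graded ones. The mapping space functor from complexes to spaces is lax symmetric monoidal. By change of enrichment \cite{GH}, passage to the underlying $\infty$-category is a lax monoidal functor on dg categories, and it takes quasi-equivalences to equivalences. So $\F$ gives a non-unital category object $X$ in $\infty$-categories. Here $X_0$ is the set of manifolds, and $X_1$ is the disjoint union of the $\infty$-categories underlying the $\F(M,M')$.

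Choose a weak identity $I$ for each $M$. The functor $I\#-$ is an equivalence, and it is equivalent to its own square because $I\#I\cong I$. Hence it is equivalent to the identity. The same holds for $-\#I$. So Haugseng's theorem applies, and gives a category object in $\infty$-categories with a discrete set of objects. This is an $(\infty,2)$-category.
\end{proof}

\begin{remark}
Our construction does not allow the empty sequence as a strict identity. Nodes without edges could then move around one another, so Lemma~\ref{disks} and the contractibility used in Proposition~\ref{extend} would fail. As in \cite{JK}, any such braiding has to be carried by the weak identities.
\end{remark}

\end{document}
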